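\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\gH}{\mathfrak H}
\newcommand{\gF}{\mathfrak F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\Or}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sP}{\mathsf p}
\newcommand{\sA}{\mathsf A}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\Hs}{H_{\mathrm s}}
\newcommand{\no}[1]{{:}#1{:}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Lamb shift and radiative decay in NRQED]
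{Lamb shift and radiative decay of the excited states of the Hydrogen
atom in nonrelativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an error $o(\alpha^5)$, the positions and widths of
the excited levels of Hydrogen in the spinless Pauli-Fierz model. The
ultraviolet cutoff is fixed on the scale of the rest energy of the
electron, and there is no infrared cutoff or dipole approximation. It
follows that the $2S$ level lies above the $2P$ level by
$\frac1{6\pi}\alpha^5\log\alpha^{-1}$ plus an explicit term of order
$\alpha^5$ which contains the Bethe logarithms.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper is about the excited states of a spinless electron which is
bound by a Coulomb potential and coupled to the quantized radiation
field.

The field makes these states decay \cite{WW}, and it separates the $2S$
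and $2P$ levels \cite{LR}. Bethe \cite{Bethe} explained the separation
by second order perturbation theory and mass renormalization. Formal
calculations which include retardation can be found in \cite{AF,Gro}.
The effect has size $\alpha^5\log\alpha^{-1}$. The logarithm is built up
by all photon energies between the binding energy, of order $\alpha^2$,
and the rest energy of the electron, of order one.

The rigorous theory of radiative decay goes back to Bach, Fr\"ohlich and
Sigal \cite{BFS1,BFS2}. Decay laws were then proved in \cite{HHH,AFFS},
and resonances were constructed without infrared regularization in
\cite{Sigal,BBP}. These works treat the whole interaction as a small
perturbation of the atom. In units of the rest energy, this forces the
ultraviolet cutoff to vanish with $\alpha$. The usual choice is a cutoff
of order $\alpha^2$, which removes the photons responsible for Bethe's
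logarithm.

For a cutoff of order one, the results known to us concern the ground
state. Hainzl and Seiringer \cite{HS} found its shift to first order in
the coupling to the field. Barbaroux, Chen, Vougalter and Vugalter
\cite{BCVV2} found a term $\alpha^5\log\alpha^{-1}$ in the binding
energy, and Barbaroux and Vugalter \cite{BV} showed that this term does
not come from the self-energy. All these proofs use the variational
principle, which says nothing about levels embedded in the continuum.
To our knowledge, it has remained open to derive the $2S$--$2P$
splitting from the Hamiltonian, or to prove a decay law with such a
cutoff. One difficulty is that the self-energy is now as large as the
level spacing, and that the mass correction exceeds the line width by a
factor $\alpha^{-2}$.

We solve both problems here. From \cite{BV}, and its predecessor
\cite{BCVV1}, we take the following idea. One expands the true state
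along a few dressed vectors and estimates the remainder in the free
energy norm $\|\cdot\|_*$. One also splits the photons at an energy
depending on $\alpha$. Above that energy $\|\cdot\|_*$ controls the
ordinary norm, and below it a pull-through formula is used instead.

We apply this to a solution of the time dependent Schr\"odinger
equation. A decaying atom emits real photons, so the soft photon bound
of \cite{BV} has no direct analogue. It is replaced by a bound on
\emph{incoming} photons. In place of the variational principle, we pair
the solution with a trial function whose resonant photons are all
incoming. This gives a differential equation for the amplitude of the
excited state, as in the time dependent resonance theory of \cite{SW}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The model}

The one-photon space consists of the fields $F\in L^2(\R^3;\mathbb C^3)$
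with $k\cdot F(k)=0$. Let $\gF$ be the symmetric Fock space over it,
with vacuum $\Omega$ and annihilation operators $a(F)$, antilinear in
$F$. We write $\omega=|k|$, $H_f=\mathrm d\Gamma(\omega)$ and
$P_f=\mathrm d\Gamma(k)$. The vector potential is $A=A^++A^-$, where
$A^-_j(x)=a(G_{x,j})$, $A^+_j(x)=a^*(G_{x,j})$ and
\[
 G_{x,j}(k)=\frac{\kappa(|k|)}{2\pi|k|^{1/2}}\,e^{-ik\cdot x}
 \Big(\mathbf e_j-\frac{k_jk}{|k|^2}\Big),\qquad j=1,2,3 .
\]
The cutoff $\kappa$ is a compactly supported $C^1$ function with values
in $[0,1]$, equal to $1$ near the origin. It does not depend on
$\alpha$.

We take $\hbar=c=1$ and bare mass $1/2$. On $\gH=L^2(\R^3)\otimes\gF$,
with $p=-i\nabla_x$, let
\[
 T=\no{(p-\sqrt\alpha A(x))^2}+H_f,\qquad H=T+V,\qquad
 V=-\frac{\alpha}{|x|},
\]
where the colons stand for normal ordering. For small $\alpha$ both
operators are self-adjoint on $D(p^2+H_f)$. The fibre of $T$ at total
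momentum $\xi$ and its lowest energy are
\[
 T(\xi)=\no{(\xi-P_f-\sqrt\alpha A(0))^2}+H_f,\qquad
 E(\xi)=\inf\mathrm{spec}\,T(\xi).
\]
We use the known fact \cite{BCFS,Chen,Hi} that
\[
 \Sigma_0:=\inf\mathrm{spec}\,T=E(0).
\]

Let $h=-\Delta-1/|y|$, with eigenvalues $e_n=-1/(4n^2)$. Let $\varphi$
be a normalized eigenfunction with quantum numbers $n\geq2$ and $l$, and
put $\varphi_\alpha(x)=\alpha^{3/2}\varphi(\alpha x)$. Let
$\rho=\rho_{nl}$ be the sum of the spectral measures of $h-e_n$ in the
three vectors $\partial_j\varphi$. It satisfies the classical sum rules
\cite{BS}
\begin{equation}\label{sumrules}
 \int\mathrm d\rho=-e_n,\qquad
 \int s\dd\rho(s)=2\pi|\varphi(0)|^2=\frac{\delta_{l0}}{4n^3},
\end{equation}
and $\int|s|^{5/4}\dd\rho<\infty$ by Lemma~\ref{lem:hydrogen}. Since
$2\nabla=-[h,y]$, the isolated point $0$ of the spectrum of $h-e_n$ is
not in the support of $\rho$. Define
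\[
 \Gamma_{nl}=\frac{16}{3}\int_{s<0}|s|\dd\rho(s).
\]
For $l\geq1$, \eqref{sumrules} gives $\Gamma_{nl}>0$. The same holds for
$l=0$ and $n\geq3$, because the dipole matrix element between $nS$ and
$2P$ is not zero \cite[\S63]{BS}. By parity, $\Gamma_{20}=0$.

Our first main result is the following.

\begin{theorem}[Position and width of the excited levels]\label{thm:1}
There is a function $m(\alpha)$, independent of $n$ and $l$, with the
following property. Set
\begin{equation}\label{Enl}
 E_{nl}=\Sigma_0-\frac{m(\alpha)\,\alpha^2}{2n^2}
 +\frac{4\,\delta_{l0}}{3\pi n^3}\,\alpha^5\log\alpha^{-1}
 +d_{nl}\,\alpha^5 ,
\end{equation}
with
\begin{align*}
 d_{nl}&=\frac{2c_\kappa\delta_{l0}}{3\pi n^3}
   -\frac8{3\pi}\int s\log|s|\dd\rho(s)-b\,\|\Delta\varphi\|^2,\\
 c_\kappa&=\lim_{s\downarrow0}\Big(\log s+\int_s^\infty
   \frac{\kappa(\omega)^2\dd\omega}{\omega(1+\omega)^2}\Big),\qquad
 b=\frac{32}{15\pi}\int_0^\infty
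   \frac{\kappa(\omega)^2\dd\omega}{(1+\omega)^3}.
\end{align*}
If $n\geq2$ and $(n,l)\neq(2,0)$, then
\begin{equation}\label{main}
 \lim_{\alpha\to0}\ \sup_{t\geq0}\
 \Big|\la\varphi_\alpha\otimes\Omega,\,e^{-itH}\varphi_\alpha\otimes\Omega\ra
 -e^{-itE_{nl}}\,e^{-t\alpha^5\Gamma_{nl}/2}\Big|=0 .
\end{equation}
For $(n,l)=(2,0)$, \eqref{main} holds with the supremum taken over
$0\leq t\leq\tau\alpha^{-5}$, for every fixed $\tau$.
\end{theorem}

The proof occupies Section~\ref{S:proof} and rests on the a priori
bounds of Section~\ref{S:bounds}. Formula \eqref{main} determines
$E_{nl}$ up to $o(\alpha^5)$. The levels are thus identified through the
dynamics; we do not construct poles of a continued resolvent. Nor do we
treat the much slower two-photon decay of the $2S$ state.

\begin{corollary}[Line shape and Lamb shift]
As $\alpha\to0$, the spectral measure of $\alpha^{-5}(H-E_{nl})$ in the
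state $\varphi_\alpha\otimes\Omega$ converges weakly to the centred
Lorentzian of full width $\Gamma_{nl}$, which for $2S$ is the Dirac mass
at $0$. The centres of the $2S$ and $2P$ lines satisfy
\begin{equation}\label{lamb}
 E_{20}-E_{21}=\frac{\alpha^5}{12\pi}\Big(\log\frac4{\alpha^2}
 -\log\frac{k_0(2,0)}{k_0(2,1)}+c_\kappa
 -\frac{16}{15}\int_0^\infty\frac{\kappa(\omega)^2\dd\omega}{(1+\omega)^3}\Big),
\end{equation}
where $\log k_0(n,l)=4n^3\int s\log(4|s|)\dd\rho_{nl}(s)$ is the Bethe
logarithm.
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:1} and L\'evy's continuity
theorem. For the second, insert \eqref{sumrules} and
$\|\Delta\varphi\|^2=\frac1{2n^3(2l+1)}-\frac3{16n^4}$ into \eqref{Enl}.
\end{proof}

As $\kappa\to1$, the sum of the last two terms in the bracket of
\eqref{lamb} tends to $-23/15$. With the physical constants,
\eqref{lamb} then gives about $929$~MHz. The measured $1058$~MHz
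includes spin and relativistic effects which the model does not contain.
Here the limit $\alpha\to0$ is taken first. Removing the cutoff at fixed
$\alpha$ is a different problem, see \cite{LL,Fu}.

The coefficient of the logarithm in \eqref{Enl} is Bethe's. It equals
$\frac{16}{3\pi}\int s\dd\rho$. The ground state coefficient printed in
\cite{BV} has the same form with another numerical factor. No formula of
that paper is used below.

The second main result shows that $m(\alpha)$ is the mass of the free
dressed electron at atomic momenta. It also explains the constant $b$.

\begin{theorem}[Renormalized mass]\label{thm:2}
Uniformly for $|\xi|\leq\alpha$,
\[
 E(\xi)=\Sigma_0+\frac{|\xi|^2}{2m(\alpha)}-b\,\alpha|\xi|^4+o(\alpha^5).
\]
This determines $m(\alpha)$ up to $o(\alpha^3)$. Moreover,
\[
 \frac1{2m(\alpha)}=1-\frac{8\alpha}{3\pi}
 \int_0^\infty\frac{\kappa(\omega)^2\dd\omega}{1+\omega}+\Or(\alpha^{3/2}).
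\]
\end{theorem}

This is proved in subsection~\ref{S:mass}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Field energy and incoming photon bounds}\label{S:bounds}

We fix $\kappa$, $\varphi$ and an auxiliary number $\nu\geq1$, and take
$\alpha$ small. Constants may depend on the fixed data. All estimates,
including those written $o(\cdot)$, are uniform in the time $t\geq0$.
Repeated vector indices are summed. We put
\[
 \sigma=\alpha^{9/5},\qquad \delta=\alpha\sigma^{-1/2}=\alpha^{1/10},
 \qquad L=\log\alpha^{-1},
\]
and we often use the standard relations
\begin{equation}\label{standard}
 \|a(F)w\|\leq\|\omega^{-1/2}F\|\,\|H_f^{1/2}w\|,\qquad
 \|a^*(F)w\|^2=\|a(F)w\|^2+\|F\|^2\|w\|^2 .
\end{equation}

\subsection{Hard and soft photons}\label{S:split}
Photons with $|k|>\sigma$ are called hard and the others soft. The
corresponding objects carry the subscripts $>$ and $<$. Thus
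$\gH=\gF_>\otimes\gH_<$ with $\gH_<=L^2(\R^3)\otimes\gF_<$. We denote by
$\la\cdot,\cdot\ra_>$ the partial scalar product in $\gF_>$.

We conjugate all operators with $e^{ix\cdot P_>}$ and keep their names.
This is the transformation of Lee, Low and Pines, applied to the hard
photons only. It leaves $\varphi_\alpha\otimes\Omega$ unchanged. With
$P=-i\nabla_x$, we now have $p=P-P_>$ and $A_>=A_>(0)$. Setting
\[
 D=P_>+\sqrt\alpha A_>,\qquad \Pi=P-\sqrt\alpha A_<(x),\qquad
 v=\Pi-D=p-\sqrt\alpha A,
\]
we obtain
\begin{equation}\label{split}
 H=T_>+\Hs-2\,\Pi\cdot D,\qquad T_>=\no{D^2}+H_>,\qquad
 \Hs=\no{\Pi^2}+V+H_< .
\end{equation}
This is an identity of forms on the common domain $\cQ$ of $P$, $P_>$
and $H_f^{1/2}$, which contains the domain of $H$.

Following \cite{BV}, we define
\[
 \la w',w\ra_*=\la w',(p^2+H_f)w\ra,\qquad \|w\|_*=\la w,w\ra_*^{1/2},
 \qquad N(w)=\|w\|_*+\alpha\|w\| .
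\]
By \eqref{standard}, $p\cdot A^\pm=A^\pm\cdot p$ and Hardy's inequality,
\begin{equation}\label{form}
 |\la w',Hw\ra-\la w',w\ra_*|\leq C\sqrt\alpha\|w'\|_*\|w\|_*
 +C\alpha\big(\|w'\|\|w\|_*+\|w'\|_*\|w\|\big).
\end{equation}
Hence, for $z=\Or(\alpha^2)$,
\begin{equation}\label{garding}
 N(w)^2\leq4\,\Re\la w,(H-z)w\ra+C\alpha^2\|w\|^2,\qquad
 \|vw\|\leq C\alpha^{-1/2}N(w).
\end{equation}
Call $w$ \emph{gapped} if $\sigma\|w\|^2\leq2\|H_>^{1/2}w\|^2$. For
gapped $w,w'$ and $z=\Or(\alpha^2)$, \eqref{form} gives
\begin{equation}\label{gapped}
 |\la w',(H-z)w\ra-\la w',w\ra_*|\leq C\delta\,\|w'\|_*\|w\|_* .
\end{equation}
The same bounds hold for $T$, so that $\Sigma_0=\Or(\alpha^2)$, and for
$T(\xi)$ with $p=\xi-P_f$. They also hold for $T_>$ on $\gF_>$, where
$\la\cdot,\cdot\ra_*$ means the form of $K_0=H_>+P_>^2$. Since
$|P_>|\leq H_>$, we have in addition
\begin{equation}\label{Dbound}
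 |\la w',D_jw\ra|\leq\|H_>^{1/2}w'\|\big(\|H_>^{1/2}w\|+C\sqrt\alpha\|w\|\big)
 +C\sqrt\alpha\|w'\|\|H_>^{1/2}w\| .
\end{equation}

Define the one-photon vectors
\[
 \Phi^0_i=K_0^{-1}A^+_{>,i}\Omega,\qquad
 \Phi^0_{ij}=K_0^{-1}P_{>,j}\Phi^0_i .
\]
Their norms are $\Or(L^{1/2})$ and their $*$-norms are $\Or(1)$. Also
$\|H_>^{-1/2}K_0\Phi^0_{ij}\|\leq C$. The spherical averages of
$\sin^2\vartheta$ and $\sin^2\vartheta\cos^2\vartheta$ are $2/3$ and
$2/15$, whence
\begin{equation}\label{betab}
\begin{gathered}
 \beta:=4\|\Phi_1^0\|^2=\frac8{3\pi}(c_\kappa-\log\sigma)+o(1),\\
 16\,\|\xi_i\xi_j\Phi^0_{ij}\|_*^2=\big(b+\Or(\sigma)\big)|\xi|^4
 \qquad(\xi\in\R^3).
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:dressed}
The spectrum of $T_>$ below $\sigma/2$ consists of one simple eigenvalue
$\Sigma_>=\Or(\alpha^2)$. Let $\Psi$ be the normalized eigenvector with
$\la\Omega,\Psi\ra>0$, and let $K=T_>-\Sigma_>$. Then $D_i\Psi\perp\Psi$,
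and with $\Phi_i=K^{-1}D_i\Psi\in\Psi^\perp$ the following holds.
\begin{itemize}
\item[(i)] $\|\Psi-\Omega\|+\|\Psi\|_*\leq C\alpha$.
\item[(ii)] There are real numbers $\gamma,\gamma'$ such that
$\la\Phi_i,D_j\Psi\ra=\gamma\delta_{ij}$ and
$\la\Phi_i,\Phi_j\ra=\gamma'\delta_{ij}$. Moreover
$\la\Phi_i,D_j\Phi_k\ra=0$, and $\Phi^0_{ij}$ is orthogonal to $\Psi$
and to every $\Phi_k$.
\item[(iii)] $\|\Phi_i\|_*\leq C\sqrt\alpha$, and
\[
 4\gamma=\frac{8\alpha}{3\pi}\int_0^\infty
 \frac{\kappa(\omega)^2\dd\omega}{1+\omega}+\Or(\alpha^{3/2}),\qquad
 4\gamma'=\alpha\beta+\Or(\alpha\delta L).
\]
\item[(iv)] For $S\perp\Psi$,
$|\la S,D_j\Phi_i-\sqrt\alpha K_0\Phi^0_{ij}\ra|
\leq C\sqrt\alpha\,\delta\,\|H_>^{1/2}S\|$.
\end{itemize}
\end{proposition}

The proof is given in the Appendix. We can now define the mass, by
\begin{equation}\label{mass}
 \mu=1-4\gamma,\qquad \frac1{2m(\alpha)}=\mu-\frac{8}{3\pi}\alpha\sigma .
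\end{equation}

\subsection{Field energy bounds}
On $\gH_<$ we use the norms
\[
 [w]_s=\|\Xi^{s/2}w\|,\qquad \Xi=1+\alpha^{-2}(P^2+H_<).
\]
For $s=0,1$, scaling of the usual field estimates gives
$\|H_<^{s/2}A_<w\|\leq C\sigma^{1/2}\|(H_<+\sigma)^{(s+1)/2}w\|$. For
$\nabla A_<$ there is an extra factor $\sigma$. Therefore
$[A_<w]_s\leq C\sigma\delta^{-1}[w]_{s+1}$, and
\begin{equation}\label{Pi}
 [\Pi_jw-P_jw]_s\leq C\alpha^2[w]_{s+1},\qquad
 [\Pi_jw]_s\leq C\alpha[w]_{s+1}\qquad(s=0,1).
\end{equation}
The difference $\Pi^2-\no{\Pi^2}$ is a constant of order
$\alpha\sigma^2$. Thus for $z'=\Or(\alpha^2)$,
\begin{equation}\label{Hs}
 |\la w',(\Hs-z')w\ra|\leq C\alpha^2[w']_1[w]_1,\qquad
 \|(\Hs-z')w\|\leq C\alpha^2[w]_2 .
\end{equation}

We introduce the dressing map
\[
 \cI w=\Psi\otimes w+2\,\Phi_i\otimes\Pi_iw ,
\]
and the space $\cQ^\perp=\{S\in\cQ:\la\Psi,S\ra_>=0\}$. The elements of
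$\cQ^\perp$ are gapped, by Proposition~\ref{prop:dressed}(i).

The solution to be studied is a time average of the evolved excited
state. Let
\[
 u_0=\Psi\otimes(\varphi_{\alpha/\mu}\otimes\Omega),\qquad
 \eta=\nu\alpha^5,\qquad z=E_{nl}+i\eta,\qquad z'=z-\Sigma_>,
\]
and
\begin{equation}\label{u}
 u=u(t)=\eta\,e^{-itH}(H-z)^{-1}u_0 .
\end{equation}
Then $\|u\|\leq1$. We decompose
\begin{equation}\label{decomp}
 u=\cI f+R,\qquad f=\la\Psi,u\ra_>\in\gH_< .
\end{equation}

\begin{proposition}\label{prop:energy}
We have $N(u)\leq C\alpha$ and $[f]_2\leq C$. The remainder $R$ lies in
$\cQ^\perp$, and $\|R\|_*\leq C\alpha^{5/2}L^{1/2}$.
\end{proposition}

\begin{proof}
We have $(H-z)u=\eta e^{-itH}u_0$ and $N(u_0)\leq C\alpha$. By
\eqref{form}, \eqref{garding} and conservation of energy,
\begin{equation}\label{Nu}
 N(u)+N(e^{-itH}u_0)\leq C\alpha .
\end{equation}

Let $Y=P_j$ and $c_Y=\alpha$, or $Y=H_<$ and $c_Y=\alpha^2$. The group
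$e^{isY}$ preserves $N$. The operator $H^{(s)}=e^{isY}He^{-isY}$ is
obtained from $H$ by multiplying the soft form factor by a phase
$1+\Or(|s|\sigma)$ and, if $Y=P_j$, by translating $V$. So $v$ changes
by an operator $B$ with
$\|Bw\|\leq C|s|\alpha^{-1/2}\sigma^2N(w)$. We use \eqref{garding} and
$\sigma^2\leq\alpha^3$. We also use Hardy's inequality together with
$|V(x+s\mathbf e_j)-V(x)|\leq\alpha|s|\,|x|^{-1}|x+s\mathbf e_j|^{-1}$.
This gives
\[
 |\la w',(H^{(s)}-H)w\ra|\leq C|s|\,c_YN(w')N(w).
\]
The difference quotient $w=s^{-1}(e^{isY}-1)u$ solves
\[
 (H-z)w=\eta s^{-1}(e^{isY}-1)e^{-itH}u_0-s^{-1}(H^{(s)}-H)e^{isY}u .
\]
Pair this with $w$, and note that
$|\la w,Yw'\ra|\leq\|w\|_*(\|w'\|+\|w'\|_*)$. Applying \eqref{garding}
and \eqref{Nu}, and letting $s\to0$, we find
\[
 N(Yu)\leq C\alpha\big(\|Yu\|+c_Y\big).
\]
On the other hand, since $P=p+P_>$,
\[
 \|H_<u\|^2\leq\|H_<u\|_*\|u\|_*,\qquad
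 \|P_ju\|^2\leq\big(\|P_ju\|+\|P_ju\|_*\big)\|u\|_* .
\]
It follows that $\|H_<u\|\leq C\alpha^2$ and $N(P_ju)\leq C\alpha^2$.
Finally $P_iP_jf=\la\Psi,p_iP_ju\ra_>+\la P_{>,i}\Psi,P_ju\ra_>$ has
norm $\Or(\alpha^2)$. Hence $[f]_2\leq C$, and so $R\in\cQ^\perp$.

Now let $S\in\cQ^\perp$ and $[w]_2<\infty$. By \eqref{split} and
$K\Phi_i=D_i\Psi$, the terms of first order in $\Pi$ cancel in
$\la S,(H-z)\cI w\ra$. What remains is
\begin{equation}\label{offdiag}
 \la S,(H-z)\cI w\ra=2\la S_i,(\Hs-z')\Pi_iw\ra
 -4\la S,D_j\Phi_i\otimes\Pi_j\Pi_iw\ra,
\end{equation}
where $S_i=\la\Phi_i,S\ra_>$. From $P=p+P_>$ and
Proposition~\ref{prop:dressed}(iii) we get
\begin{equation}\label{Si}
 \alpha[S_i]_1\leq C\sqrt{\alpha L}\,\|S\|_*,\qquad
 \alpha\|S_i\|\leq C\delta\sqrt{\alpha L}\,\|S\|_* .
\end{equation}
With \eqref{Pi}, \eqref{Hs} and Proposition~\ref{prop:dressed}(iv), this
bounds \eqref{offdiag} by $C\alpha^{5/2}L^{1/2}[w]_2\|S\|_*$. Taking
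$w=f$ and $S=R$, we conclude from \eqref{gapped} that
\[
 \tfrac12\|R\|_*^2\leq|\la R,(H-z)R\ra|
 \leq\eta\|R\|+C\alpha^{5/2}L^{1/2}\|R\|_* .
\]
Since $\eta\|R\|\leq C\alpha^4\|R\|_*$, the proof is complete.
\end{proof}

\subsection{Incoming photon bound}
For the soft photons we pass to atomic units. Let
\[
 \cE=\alpha^2/\mu,\qquad g=\alpha^{3/2},\qquad
 M=\sigma/\cE=\mu\alpha^{-1/5},
\]
and implement $x=\mu y/\alpha$, $k=\cE q$ unitarily on $\gH_<$. Put
$\sP=-i\nabla_y$ and $\sH=\mathrm d\Gamma(|q|)$. Let $\sA=\sA^++\sA^-$
be the field with form factor
\[
 \sG_{y,j}(q)=\frac{\one(|q|\leq M)}{2\pi|q|^{1/2}}\,e^{-i\alpha q\cdot y}
 \Big(\mathbf e_j-\frac{q_jq}{|q|^2}\Big).
\]
Then $\varphi_{\alpha/\mu}$ becomes $\varphi$, and
\begin{equation}\label{units}
 \mu P^2+V=\cE h,\quad H_<=\cE\sH,\quad A_<=\cE\sA,\quad
 \mu\Pi^2=\cE(\sP-g\sA)^2 .
\end{equation}
The norm $[w]_s$ is uniformly equivalent to $\|(1+\sP^2+\sH)^{s/2}w\|$.

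\begin{proposition}\label{prop:incoming}
Let $y'\in\R^3$. Let $F=\sG_{y',j}$ or
$F=(|q|-\bar\lambda)^{-1}\sG_{y',j}$, where $|\lambda|\leq1$ and
$\Im\lambda=\mu\nu g^2$. Then for all $t\geq0$,
\[
 \|a(F)f\|\leq\|a(F)u(t)\|\leq C(1+|y'|)\,\alpha M^3 .
\]
\end{proposition}

In the second case $\|F\|$ may be of order $g^{-1}$. The sign of
$\Im\lambda$, which makes $F$ an incoming wave, is essential.

\begin{proof}
Let $\tilde F=F\min\{1,\alpha^{-2}(M-|q|)\}$. By \eqref{standard} and
\eqref{Nu}, $\|a(F-\tilde F)u\|\leq C\alpha$. Set
$F_\tau=e^{i\tau|q|}\tilde F$ and $I_i(\tau,y)=\la F_\tau,\sG_{y,i}\ra$.
Then
\[
 [a(F_\tau),H]=\cE\big(a(|q|F_\tau)-2\sqrt\alpha\,I(\tau,y)\cdot v\big).
\]
Integrating the Heisenberg equation, we obtain for $t,\tau'\geq0$ and
$w$ in the form domain of $H$ the pull-through inequality
\begin{equation}\label{pull}
\begin{split}
 \|a(F_{\tau'})e^{-itH}w\|\leq{}&\|a(F_{\tau'+\cE t})w\|\\
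 &+2\sqrt\alpha\int_0^{\cE t}\sup_s
 \|I(\tau+\tau',y)\cdot v\,e^{-isH}w\|\dd\tau .
\end{split}
\end{equation}

First take $w=u_0$, which contains no soft photon. By
Lemma~\ref{lem:correlation}, \eqref{garding} and \eqref{Nu}, the right
side is at most $C\alpha M^2\log(1+\cE t)$. Since
$u(0)=i\eta\int_0^\infty e^{itz}e^{-itH}u_0\dd t$, this yields
\begin{equation}\label{initial}
 \|a(F_{\tau'})u(0)\|\leq C\alpha M^2L\qquad(\tau'\geq0).
\end{equation}

Next let $X=\one\big(H\leq\Sigma_0-\alpha^2/(8n^2)\big)$. On the range
of $1-X$ we have $|H-z|\geq\alpha^2/C$, so \eqref{garding} and \eqref{u}
give $N((1-X)u)\leq C\eta/\alpha$. As
$\||q|^{-1/2}F_\tau\|\leq C/g$, it follows that
\begin{equation}\label{ionized}
 \|a(F_\tau)(1-X)u(t)\|\leq Cg^{-1}\eta\,\alpha^{-2}\leq Cg .
\end{equation}

Finally apply \eqref{pull} with $\tau'=0$ and $w=Xu(0)$. The first term
on the right is controlled by \eqref{initial} and \eqref{ionized}. By
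Lemmata~\ref{lem:localization} and \ref{lem:correlation}, the second is
at most
\[
 C(1+|y'|)\int_0^\infty\min\Big\{\frac{\alpha M^2}{1+\tau},
 \frac{\alpha^{-C}}{\tau^2}\Big\}\dd\tau\leq C(1+|y'|)\,\alpha M^2L .
\]
Using \eqref{ionized} once more, and $L\leq M$, we obtain the claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:1}}\label{S:proof}

We write
\[
 \zeta=z'/\cE=e_n+g^2\zeta_1 .
\]
In subsection~\ref{S:mass}, which depends only on
subsection~\ref{S:split}, we show that $\Sigma_0=\Sigma_>+o(\alpha^5)$.
Together with \eqref{Enl} and \eqref{mass}, this gives
$\Im\zeta_1=\mu\nu$ and
\begin{equation}\label{zeta1}
 \zeta_1=\frac{8M}{3\pi}e_n+\frac{4\delta_{l0}}{3\pi n^3}L+d_{nl}+i\nu+o(1).
\end{equation}
We shall compare $H$ with the form
\begin{align*}
 \sH_{\rm eff}&=h+\sH-2g\,\sP\cdot\sA+g^2\no{\sA^2}
   +g^2\big(W+\beta\,\sP^2\sH\big),\\
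 W&=\beta\,\sP_j(h-e_n)\sP_j-b\,\sP^4 .
\end{align*}
The form $W+\beta\sP^2\sH$ is bounded by $CL$ with respect to the norm
$[\,\cdot\,]_2$.

\subsection{Elimination of the hard photons}

\begin{proposition}\label{prop:eff}
Let $f'\in\gH_<$ with $[f']_{9/4}\leq C$. There is a vector
$\Theta\in\cQ$, determined by $f'$ and $\alpha$, such that
$\la\Psi,\Theta\ra_>=f'$, $\|\Theta-\Psi\otimes f'\|\leq C\alpha$, and
\[
 \la\Theta,(H-z)u\ra=\cE\,\la f',(\sH_{\rm eff}-\zeta)f\ra+o(\alpha^5),
\]
uniformly in $f'$.
\end{proposition}

\begin{proof}
Let $f''=\one(\Xi\leq\delta^{-1})f'$. Then
\begin{equation}\label{trunc}
 [f'-f'']_2\leq C\delta^{1/8},\qquad [f'']_3\leq C\delta^{-1/2}.
\end{equation}
We choose
\[
 \Theta=\cI f'+R',\qquad R'=4\sqrt\alpha\;\Phi^0_{ij}\otimes P_iP_jf'' .
\]
By Proposition~\ref{prop:dressed}(ii), $R'\in\cQ^\perp$. On the spectral
support of $R'$ we have $P^2+H_<\leq\delta\sigma\leq H_>$. Hence
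$\|R'\|_*\leq C\alpha^{5/2}$, and the first two claims follow. By
\eqref{decomp},
\[
 \la\Theta,(H-z)u\ra=(I)+(II)+(III),
\]
where the three terms are defined and estimated below.

$\bullet$ The term $(I)=\la\Theta,(H-z)R\ra$.

For $\la\cI f',(H-z)R\ra$ we use the adjoint version of \eqref{offdiag}
with $S=R$, and we replace $\Pi$ by $P$ and $f'$ by $f''$. By
\eqref{Pi}, \eqref{Hs}, \eqref{Si} and \eqref{trunc}, this costs
$C\delta^{1/8}\alpha^{5/2}L^{1/2}\|R\|_*$. The first term of
\eqref{offdiag} is then at most
\[
 C\alpha^3[f'']_3\,\|\la\Phi_i,R\ra_>\|
 \leq C\delta^{1/2}\alpha^{5/2}L^{1/2}\|R\|_* .
\]
By Proposition~\ref{prop:dressed}(iv), the second term is
$-\la K_0R',R\ra+\Or(\delta\alpha^{5/2})\|R\|_*$.

On the other hand, $p^2+H_f=K_0+(P^2+H_<)-2P\cdot P_>$. So
\eqref{gapped} and the support property of $R'$ give
\[
 \la R',(H-z)R\ra=\la K_0R',R\ra+\Or(\delta\alpha^{5/2})\|R\|_* .
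\]
The two terms containing $K_0$ cancel. Proposition~\ref{prop:energy} now
yields $(I)=\Or(\delta^{1/8}L\alpha^5)=o(\alpha^5)$.

$\bullet$ The term $(II)=\la R',(H-z)\cI f\ra$.

We apply \eqref{offdiag} with $S=R'$. Its first term vanishes by
Proposition~\ref{prop:dressed}(ii). By Proposition~\ref{prop:dressed}(iv),
\eqref{Pi}, \eqref{betab} and \eqref{trunc},
\begin{align*}
 (II)&=-16\alpha\,\la\Phi^0_{ij},\Phi^0_{i'j'}\ra_*\,
 \la P_iP_jf'',P_{i'}P_{j'}f\ra+o(\alpha^5)\\
 &=-b\alpha\la P^2f',P^2f\ra+o(\alpha^5).
\end{align*}

$\bullet$ The term $(III)=\la\cI f',(H-z)\cI f\ra$.

By \eqref{split} and Proposition~\ref{prop:dressed}(ii), we have exactly
\[
 (III)=\la f',(\Hs-4\gamma\Pi^2-z')f\ra
 +4\gamma'\la\Pi_if',(\Hs-z')\Pi_if\ra .
\]
In the first term,
$\Hs-4\gamma\Pi^2=\mu\,\no{\Pi^2}+V+H_<+\Or(\alpha^2\sigma^2)$, and
$\alpha^2\sigma^2=o(\alpha^5)$. In the second, $\Hs-z'$ equals
$\cE(h+\sH-e_n)$ up to a form of size $\Or(\alpha^3)$ with respect to
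$[\,\cdot\,]_1$. There we may also replace $\Pi_i$ by $P_i$ and
$4\gamma'$ by $\alpha\beta$, with total error $\Or(\delta L\alpha^5)$.

Adding the three terms, and using \eqref{units} and $\mu=1+\Or(\alpha)$,
proves the proposition.
\end{proof}

Let $f^{(0)}\in H^2(\R^3)$ be the component of $f$ without soft photons,
and let $f^\perp=\one(h\neq e_n)f^{(0)}$. By Lemma~\ref{lem:hydrogen}(i),
Proposition~\ref{prop:eff} applies to
$f'=(h-e_n)^{-1}f^\perp\otimes\Omega$. Since $\|(H-z)u\|=\eta$, it gives
$\la f',(\sH_{\rm eff}-\zeta)f\ra=\Or(g^2)$. The left side is
$\|f^\perp\|^2+\Or(gM)$. Interpolating with
$\|f^\perp\|_{H^2}\leq C$, we get
\begin{equation}\label{fperp}
 \|f^\perp\|\leq C(gM)^{1/2},\qquad
 \|f^\perp\|_{H^{7/4}}\leq C(gM)^{1/16}.
\end{equation}

\subsection{The trial function}
From now on we take
\[
 f'=\varphi\otimes\Omega+g\chi,\qquad
 \chi=2\,(h+\sH-\bar\zeta)^{-1}\sA^+\cdot\sP\,\varphi\otimes\Omega .
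\]
Let $(\psi_r)$ be an orthonormal eigenbasis of the finite dimensional
range of $\one(h\leq e_n)$, with eigenvalues $\epsilon_r$. Put
$\lambda_r=\zeta-\epsilon_r$. We split the one-photon vector $\chi$ as
$\chi=\chi'+\chi''$, where $\chi'=\one(h>e_n)\chi$ and
\[
 \chi''=\sum_r\psi_r\otimes a^*(\chi_r)\Omega,\qquad
 \chi_r=2\int\overline{\psi_r(y')}\,(\sP_j\varphi)(y')\,
 \frac{\sG_{y',j}}{|q|-\bar\lambda_r}\dd y' .
\]
Lemma~\ref{lem:hydrogen}(ii), applied for each $q$, gives
\begin{equation}\label{chi1}
 \|(1+\sP^2)^{9/8}\chi'\|+\||y|\,\sP\chi'\|\leq CM .
\end{equation}
Direct integration gives $g\|(1+|q|)^{9/8}\chi_r\|\leq C$ and
$|\la\sG_{y,j},\chi_r\ra|\leq CML$. Consequently
\begin{equation}\label{chi2}
 [f']_{9/4}\leq C,\qquad
 \|\sA^-\chi\|+\|\sA^-\cdot\sP\chi\|\leq CM^2 .
\end{equation}
By Proposition~\ref{prop:incoming} and the decay of the eigenfunctions,
\begin{equation}\label{chi3}
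 \|a(\chi_r)f\|\leq C\alpha M^3 .
\end{equation}

\begin{proposition}\label{prop:amplitude}
Let $c_0(t)=\la u_0,u(t)\ra=\la\varphi,f^{(0)}\ra$. Then
$\la f',f\ra=c_0(t)+o(1)$, and
\[
 g^{-2}\la f',(\sH_{\rm eff}-\zeta)f\ra
 =-i\big(\nu+\tfrac12\Gamma_{nl}\big)\,c_0(t)+o(1).
\]
\end{proposition}

\begin{proof}
The first claim follows from \eqref{chi1} and \eqref{chi3}. By the
definition of $\chi$, the terms of order $g$ cancel in
$(\sH_{\rm eff}-\bar\zeta)f'$, so that in the sense of forms
\begin{equation}\label{residual}
\begin{split}
 g^{-2}(\sH_{\rm eff}-\bar\zeta)f'={}&
 \big((W-\bar\zeta_1)\varphi\otimes\Omega-2\sA^-\cdot\sP\chi\big)
 +\sA^+\cdot\sA^+\varphi\otimes\Omega\\
 &+\big(-2\sA^+\cdot\sP+g\,\no{\sA^2}+g(W+\beta\sP^2\sH)\big)(\chi'+\chi'').
\end{split}
\end{equation}
We pair this with $f$ and treat the terms in three groups.

$\bullet$ Terms containing photons, none of them resonant.

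We have $\|\sG_{y,j}-\sG_{0,j}\|\leq C\alpha M^2|y|$. With
Proposition~\ref{prop:incoming} for $F=\sG_{0,j}$, this gives for every
one-photon vector $w$
\[
 |\la\sA^+_jw,f\ra|\leq C\alpha M^3\|(1+|y|)w\| .
\]
So $\sA^+\cdot\sA^+\varphi\otimes\Omega$ and $\sA^+\cdot\sP\chi'$
contribute $\Or(\alpha M^4)=o(1)$. By \eqref{chi1}, the other terms with
$\chi'$ in the second line of \eqref{residual} contribute
$\Or(gM^3)=o(1)$.

$\bullet$ Terms with $\chi''$ in the second line of \eqref{residual}.

The operators $\sA^+\cdot\sP$ and $g\sA^+\cdot\sA^+$ commute with
$a^*(\chi_r)$. By \eqref{chi3} they contribute $\Or(\alpha M^4)$. The
term $2g\sA^+\cdot\sA^-\chi''$ has norm $\Or(gM^3)$, and
$\sA^-\cdot\sA^-\chi''=0$. Since
$\|(|q|-\bar\lambda_r)\chi_r\|\leq CM$, \eqref{chi3} shows that
$g\beta\sP^2\sH\chi''$ contributes $\Or(gLM)$.

For the term with $W$, let $f_r$ be the vacuum component of
$g\,a(\chi_r)f$. Then $\|f_r\|_{H^2}\leq C$, and $\|f_r\|\leq g$ by
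\eqref{chi3}. Hence $\|f_r\|_{H^{7/4}}\leq Cg^{1/8}$. Eigenfunctions
belong to $H^{9/4}$, so $\|W\psi_r\|_{H^{-7/4}}\leq CL$. The
contribution $\sum_r\la W\psi_r,f_r\ra$ is therefore $o(1)$.

$\bullet$ Terms without photons.

By \eqref{fperp}, \eqref{chi2} and $\|W\varphi\|_{H^{-7/4}}\leq CL$,
their pairing with $f^\perp$ is
$\Or\big(M^2(gM)^{1/2}+L(gM)^{1/16}\big)=o(1)$. These terms are obtained
from $\varphi$ by a rotation invariant linear map, and each angular
momentum occurs only once in $\ker(h-e_n)$. Their projection on that
space is thus a multiple of $\varphi$. So they contribute
$(\zeta_2-\zeta_1)c_0(t)+o(1)$, where
\[
 \zeta_2=\la\varphi,W\varphi\ra
 -4\big\la\sA^+\cdot\sP\varphi\otimes\Omega,\,
 (h+\sH-\zeta)^{-1}\sA^+\cdot\sP\varphi\otimes\Omega\big\ra .
\]

It remains to compute $\zeta_2$. Since
$\int_0^M\|(h+\omega-\zeta)^{-1}\|\dd\omega\leq CM$, replacing
$e^{-i\alpha q\cdot y}$ by $1$ costs $\Or(\alpha M^3)$. Hence
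\[
 \zeta_2=\beta\int s\dd\rho-b\|\Delta\varphi\|^2
 -\frac8{3\pi}\int\mathrm d\rho(s)\int_0^M
 \frac{\omega\dd\omega}{\omega+s'}+o(1),\qquad s'=s-g^2\zeta_1 .
\]
The inner integral is $M-s'\log(M+s')+s'\log s'$, and $\Im s'<0$. Near
the support of $\rho$ its derivative in $s'$ is $\Or(L)$, so we may
replace $s'$ by $s-i0$. Moreover $\int s\log(1+s/M)\dd\rho\to0$. By
\eqref{betab} we have
$\beta+\frac8{3\pi}\log M=\frac8{3\pi}(c_\kappa+2L)+o(1)$. With
\eqref{sumrules}, we arrive at
\[
 \zeta_2=\frac{8M}{3\pi}e_n+\frac{4\delta_{l0}}{3\pi n^3}L+d_{nl}
 -\frac i2\Gamma_{nl}+o(1).
\]
Subtracting \eqref{zeta1} completes the proof.
\end{proof}

\subsection{Proof of the decay law}
Let $\Theta$ be the vector associated with the trial function $f'$ by
Proposition~\ref{prop:eff}. It does not depend on $t$. Set
\[
 c(t)=\la\Theta,u(t)\ra,\qquad z_0=E_{nl}-\tfrac i2\alpha^5\Gamma_{nl}.
\]
Propositions~\ref{prop:eff} and \ref{prop:amplitude} give
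$c(t)=c_0(t)+o(1)$ and
\begin{equation}\label{ode}
 i\dot c(t)-z\,c(t)=\la\Theta,(H-z)u(t)\ra=(z_0-z)\,c(t)+o(\alpha^5).
\end{equation}
Therefore
\[
 |c(t)-e^{-itz_0}c(0)|\leq o(\alpha^5)\int_0^te^{-s\alpha^5\Gamma_{nl}/2}\dd s .
\]
The right side is $o(1)$ uniformly on the time interval stated in
Theorem~\ref{thm:1}. On that interval we thus have
\begin{equation}\label{averaged}
 \la u_0,e^{-itH}u(0)\ra=e^{-itz_0}\la u_0,u(0)\ra+o(1).
\end{equation}

We finally remove the time average. At $t=0$ the middle term of
\eqref{ode} equals $\eta\la\Theta,u_0\ra=\eta$. Hence
$c_0(0)=i\nu/(\nu+\frac12\Gamma_{nl})+o(1)$. The resolvent identity
gives $\|u(0)\|^2=\Im c_0(0)$, and so
\[
 \|u(0)-iu_0\|^2=1-\Im c_0(0)\leq\frac{\Gamma_{nl}}{2\nu}+o(1).
\]
Also $\|u_0-\varphi_\alpha\otimes\Omega\|=o(1)$. Inserting these facts
into \eqref{averaged}, we see that the limit superior of the supremum in
\eqref{main} is at most $(2\Gamma_{nl}/\nu)^{1/2}$. That supremum does
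not depend on $\nu$, and $\nu$ is arbitrary. This proves
Theorem~\ref{thm:1}.\qed

\subsection{Proof of Theorem~\ref{thm:2}}\label{S:mass}
Let $|\xi|\leq\alpha$. With $K_\xi=K-2\xi\cdot D$ and
$D_<=P_<+\sqrt\alpha A_<(0)$, we have
\begin{equation}\label{fibre}
 T(\xi)=\Sigma_>+|\xi|^2+K_\xi+2(D-\xi)\cdot D_<+\no{D_<^2}+H_< .
\end{equation}

$\bullet$ The hard photons.

By \eqref{gapped} and \eqref{Dbound}, $K_\xi$ agrees on $\Psi^\perp$
with the form $\la\cdot,\cdot\ra_*$ up to a relative error $C\delta$.
Also $\la\Psi,K_\xi\Psi\ra=0$, and
$|\la S,K_\xi\Psi\ra|\leq C\alpha^{3/2}\|S\|_*$ for $S\perp\Psi$. So the
bottom of the spectrum of $K_\xi$ is an eigenvalue
$\varepsilon=\Or(\alpha^3)$. Write the eigenvector as
$\Psi+2\Phi_\xi+R_\xi$, with $\Phi_\xi=\xi_i\Phi_i$ and
$R_\xi\perp\Psi$. For $S\perp\Psi$ the eigenvalue equation reads
\[
 \la S,(K_\xi-\varepsilon)R_\xi\ra
 =4\la S,\xi\cdot D\,\Phi_\xi\ra+2\varepsilon\la S,\Phi_\xi\ra .
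\]
With Proposition~\ref{prop:dressed}(iv), this gives
$\|R_\xi-4\sqrt\alpha\,\xi_i\xi_j\Phi^0_{ij}\|_*\leq C\delta\alpha^{5/2}$.
Pairing the eigenvalue equation with $\Psi+2\Phi_\xi$ and using
\eqref{betab}, we get
\begin{equation}\label{eps}
\begin{split}
 \varepsilon\big(1+\Or(\alpha^3L)\big)
 &=-4\gamma|\xi|^2-4\la\xi\cdot D\,\Phi_\xi,R_\xi\ra\\
 &=-4\gamma|\xi|^2-b\alpha|\xi|^4+o(\alpha^5).
\end{split}
\end{equation}
Let $\Psi_\xi$ be the normalized eigenvector. Vectors $S\perp\Psi_\xi$
are gapped, and \eqref{Dbound} gives
\[
 |\la S,D_j\Psi_\xi\ra|\leq C\sqrt\alpha\|H_>^{1/2}S\|,\qquad
 \xi':=\xi-\la\Psi_\xi,D\Psi_\xi\ra=\xi+\Or(\alpha^2).
\]

$\bullet$ The soft photons.

Let $E_>=\Sigma_>+|\xi|^2+\varepsilon$ and
$T_<=H_<+\no{D_<^2}-2\xi'\cdot D_<$. Consider a vector
$\Psi_\xi\otimes w+S$ with $\la\Psi_\xi,S\ra_>=0$. If $S=0$, the
expectation of $T(\xi)-E_>$ is $\la w,T_<w\ra$, by \eqref{fibre}. In
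general, by \eqref{gapped}, it is at least
\[
 \la w,T_<w\ra-C\sqrt\alpha\|S\|_*\|D_<w\|+\tfrac12\|S\|_*^2
 \geq\la w,(T_<-C\alpha D_<^2)w\ra .
\]
By \eqref{standard} and $|P_<|\leq H_<$, both $T_<$ and
$T_<-C\alpha D_<^2$ lie between the two operators
\[
 (1\pm C\alpha)(H_<+P_<^2)-2\sqrt\alpha\,\xi'\cdot A_<(0)
 \pm C\alpha^2\sigma^2 .
\]
In the lower one, drop $P_<^2$ and complete the square. In the upper
one, use the trial vector $\Omega+a^*(F)\Omega$ with
$F=2\sqrt\alpha\,\omega^{-1}\one(\alpha\sigma<\omega<\sigma)\,\xi'_jG_{0,j}$.
Both give $-\frac8{3\pi}\alpha\sigma|\xi|^2$ up to
$\Or(\alpha^4\sigma+\alpha^2\sigma^2)=o(\alpha^5)$.

Together with \eqref{eps} and \eqref{mass}, this shows that
\[
 E(\xi)=\Sigma_>+\frac{|\xi|^2}{2m(\alpha)}-b\alpha|\xi|^4+o(\alpha^5).
\]
For $\xi=0$ we obtain $\Sigma_0=\Sigma_>+o(\alpha^5)$, and the first
formula of the theorem follows. The second follows from \eqref{mass} and
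Proposition~\ref{prop:dressed}(iii).\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Auxiliary estimates}

\subsection{Estimates on $\Psi$ and $\Phi_i$}
Here we prove Proposition~\ref{prop:dressed}. Only hard photons occur,
and we write $A^\pm$ for $A^\pm_>$. The vectors $\Psi_2$ and $\Psi_3$
below are, up to notation and the cutoff $\sigma$, those of
\cite{BCVV1,BV}.

By \eqref{gapped}, $T_>\geq\sigma/2$ on $\Omega^\perp$, while
$\la\Omega,T_>\Omega\ra=0$. The min-max principle gives the statement on
the spectrum, with $\Sigma_>\leq0$ and $\la\Omega,\Psi\ra\neq0$. Then
\eqref{garding} gives $\Sigma_>\geq-C\alpha^2$ and
$\|\Psi\|_*\leq C\alpha$.

The group $O(3)$ acts on transversal fields by
$F(k)\mapsto OF(O^{-1}k)$. It commutes with $T_>$ and $K_0$, and $D$
transforms as a vector. Hence $\Psi$ is invariant. Under $O=-1$ the
vectors $D_i\Psi$ and $\Phi_i$ are odd, while $\Omega$, $\Psi$ and
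$\Phi^0_{ij}$ are even. Invariant tensors of rank two are multiples of
$\delta_{ij}$, and $\Phi^0_{ij}$ is traceless by transversality. This
proves $D_i\Psi\perp\Psi$, $\Phi_i\perp\Omega$, and (ii).

Let $\cC$ be the class of vectors with a bounded number of photons whose
kernels have bounded support and are bounded by $C\prod_j|k_j|^{-1}$,
all uniformly in $\alpha$. The operators $A^\pm$, $P_>$ and
$K_0^{-1}P_>$ preserve $\cC$. For $w\in\cC$,
\begin{equation}\label{class}
 \|w\|+\|w\|_*\leq C,\qquad
 |\la S,w\ra|\leq CL^{1/2}\|S\|_*\quad(S\perp\Omega).
\end{equation}
Write $T_>=K_0+\sqrt\alpha\,T_1+\alpha T_2$, with $T_1=2P_>\cdot A$ and
$T_2=\no{A^2}$. Since $|k_1|+|k_2|\geq(|k_1||k_2|)^{1/2}$, the vectors
\[
 \Psi_2=-K_0^{-1}A^+\cdot A^+\Omega,\qquad \Psi_3=-K_0^{-1}T_1\Psi_2
\]
belong to $\cC$. The function
$\Psi^{\rm trial}=\Omega+\alpha\Psi_2+\alpha^{3/2}\Psi_3$ satisfies
$K\Psi^{\rm trial}\in\alpha^2\cC$. The remainder
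$Z=\la\Omega,\Psi\ra^{-1}\Psi-\Psi^{\rm trial}$ is orthogonal to
$\Omega$, and $KZ=-K\Psi^{\rm trial}$. By \eqref{gapped} and
\eqref{class},
\[
 \|Z\|_*\leq C\alpha^2L^{1/2},\qquad \|Z\|\leq C\alpha\delta L^{1/2}.
\]
This gives $\la\Omega,\Psi\ra=1+\Or(\alpha^2)$ and (i). With
\eqref{Dbound}, it also gives
\begin{equation}\label{DPsi}
 |\la S,D_i\Psi-\sqrt\alpha A^+_i\Omega-\alpha P_{>,i}\Psi_2\ra|
 \leq C\alpha^{3/2}L^{1/2}\|S\|_*\qquad(S\perp\Omega).
\end{equation}

Next, $T_1\Phi_i^0=2A^+\cdot P_>\Phi^0_i$ has a kernel bounded by
$C(|k_1||k_2|)^{-1/2}$. Therefore
$\Phi_i^1=K_0^{-1}(P_{>,i}\Psi_2-T_1\Phi^0_i)$ belongs to $\cC$. We have
\[
 K(\sqrt\alpha\Phi^0_i+\alpha\Phi_i^1)
 -\sqrt\alpha A^+_i\Omega-\alpha P_{>,i}\Psi_2
 \in\alpha^{3/2}T_2\Phi^0_i-\sqrt\alpha\,\Sigma_>\Phi^0_i+\alpha^{3/2}\cC .
\]
Here $T_2\Phi_i^0=A^+\cdot(A^++2A^-)\Phi^0_i$. So the right side, paired
with $S\perp\Omega$, obeys the same bound as \eqref{DPsi}. Taking
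$S=\Phi_i-\sqrt\alpha\Phi^0_i-\alpha\Phi^1_i$ and using \eqref{gapped},
we get $\|S\|_*\leq C\alpha^{3/2}L^{1/2}$. Thus
$Z_i=\Phi_i-\sqrt\alpha\Phi^0_i$ satisfies
\[
 \|Z_i\|_*\leq C\alpha,\qquad \|Z_i\|\leq C\delta\sqrt{\alpha L}.
\]
Together with \eqref{DPsi} and
$\|\Phi_1^0\|_*^2=\frac2{3\pi}\int_\sigma^\infty\kappa^2(1+\omega)^{-1}\dd\omega$,
this proves (iii).

For (iv), write
\[
 D_j\Phi_i-\sqrt\alpha K_0\Phi^0_{ij}
 =P_{>,j}Z_i+\sqrt\alpha A^+_j\Phi_i+\sqrt\alpha A^-_jZ_i
 +\alpha A^-_j\Phi^0_i .
\]
The vector $A_j^-\Phi_i^0$ is a bounded multiple of $\Omega$, and
$|\la S,\Omega\ra|\leq C\alpha\|S\|$ for $S\perp\Psi$. Paired with such
an $S$, the four terms are therefore bounded by $C\|H_>^{1/2}S\|$ times
$\alpha$, $\alpha L^{1/2}$, $\sqrt\alpha\,\delta$ and $\alpha\delta$
respectively.\qed

\subsection{Localization of the electron}
We need a weak form of the decay estimates of \cite{BFS1,Gr}, with
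control of the dependence on $\alpha$.

\begin{lemma}\label{lem:localization}
For $X=\one\big(H\leq\Sigma_0-\alpha^2/(8n^2)\big)$ we have
$\||x|\,vX\|\leq C\alpha^{-2}$.
\end{lemma}

\begin{proof}
Let $V_0=V\one(|x|<16n^2/\alpha)$ and $\tilde H=H-V_0$, so that
$\tilde H\geq\Sigma_0-\alpha^2/(16n^2)$. For $r\geq1$ put
$\theta=r\sin(x_j/r)$. The operator
\[
 B=\tilde H\theta X-\theta XH
 =(-2i\nabla\theta\cdot v-\Delta\theta-\theta V_0)X
\]
is bounded uniformly in $r$ and $\alpha$. Moreover
$\theta X=\int_0^\infty e^{-s\tilde H}Be^{sH}X\dd s$. Hence $\theta X$,
and then $\tilde H\theta X$ and $\theta vX$, have norm at most
$C\alpha^{-2}$. Let $r\to\infty$ and use Fatou's lemma.
\end{proof}

\subsection{Estimate of the function $I(\tau,y)$}

\begin{lemma}\label{lem:correlation}
With the notation of the proof of Proposition~\ref{prop:incoming}, we
have for $\tau>0$
\[
 |I(\tau,y)|\leq C\min\Big\{\frac{M^2}{1+\tau},\
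 \frac{\alpha^{-C}(1+|y|+|y'|)}{\tau^2}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $r=\alpha(y'-y)$. According to the choice of $F$, let
$\mathfrak m(\omega)=1$ or $\mathfrak m(\omega)=(\omega-\lambda)^{-1}$.
Then $4\pi^2I_i(\tau,y)$ is the average over $M'\in[M-\alpha^2,M]$ of
\[
 \int_0^{M'}\omega\,\mathfrak m(\omega)\,e^{-i\omega\tau}J(\omega r)\dd\omega,
 \qquad
 J(x)=\int_{S^2}(\delta_{ij}-\hat q_i\hat q_j)\,e^{i\hat q\cdot x}\dd\hat q .
\]
We have $\int_0^M|\mathfrak m|\leq CM$ and $|J(x)|\leq C(1+|x|)^{-1}$.
This gives the first bound if $\tau\leq1$ or $|r|\geq\tau/2$.

If $\tau>1$ and $|r|<\tau/2$, move the contour to the rays $\omega=-is$
and $\omega=M'-is$, $s\geq0$. No pole is crossed, because
$\Im\lambda>0$. On these rays the integrand is at most
$C(M+s)e^{-s\tau/2}$. This completes the proof of the first bound.

For $|r|\geq\tau/2$ the second bound follows from the first. For
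$|r|<\tau/2$, consider the function
$\omega\,\mathfrak m(\omega)\min\{1,\alpha^{-2}(M-\omega)\}$ on $[0,M]$.
It vanishes at both endpoints, and its derivative has supremum and total
variation at most $\alpha^{-C}$. Since $\tau-\hat q\cdot r\geq\tau/2$,
two integrations by parts in $\omega$ give the claim.
\end{proof}

\subsection{Estimates on the resolvent of $h$}

\begin{lemma}\label{lem:hydrogen}
{\rm(i)} If $w\in H^2$ and $(h-\lambda)w=\psi\in H^1$, then
\[
 \|w\|_{H^{9/4}}\leq
 C\big(\|w\|_{H^2}+|\lambda|\|w\|_{H^1}+\|\psi\|_{H^1}\big).
\]
In particular the eigenfunctions of $h$ lie in $H^{9/4}$, and
$\int|s|^{5/4}\dd\rho<\infty$.

{\rm(ii)} If $\Re\lambda\leq\frac12(e_n+e_{n+1})$ and
$w=(h-\lambda)^{-1}\one(h>e_n)\psi$, then
\[
 \|w\|_{H^{9/4}}+\||y|\nabla w\|\leq C\big(\|\psi\|_{H^1}+\||y|\psi\|\big),
\]
uniformly in $\lambda$.
\end{lemma}

\begin{proof}
(i) Since $H^2\subset L^\infty$, Hardy's inequality shows that
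$\nabla(w/|y|)$ lies in $L^{4/3}+L^2\subset H^{-3/4}$. Hence
$\|w/|y|\|_{H^{1/4}}\leq C\|w\|_{H^2}$. Now use
$-\Delta w=\psi+\lambda w+w/|y|$. The claim on $\rho$ follows because
$D(|h|^{5/8})=H^{5/4}$, by interpolation.

(ii) Let $\tilde h=h+\one(h\leq e_n)$. Then
$(\tilde h-\lambda)w=\one(h>e_n)\psi$, and
$|s-\lambda|\geq(1+|s|+|\lambda|)/C$ for $s$ in the spectrum of
$\tilde h$. So (i) gives the bound on $\|w\|_{H^{9/4}}$. Next,
\[
 (\tilde h-\lambda)y_jw=y_j\one(h>e_n)\psi+[\tilde h,y_j]w ,
\]
and $[\tilde h,y_j]$ equals $-2\partial_j$ plus a bounded operator of
finite rank. The identity is justified by first replacing $y_j$ with
$r\sin(y_j/r)$. It bounds $\|y_jw\|_{H^2}$, which proves the claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
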